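\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\tl}{\tilde}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sJ}{\mathsf{J}}
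\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\er}{\mathfrak{e}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[The Gross--Pitaevskii equation in the thermodynamic limit]{The Gross--Pitaevskii equation and its Hamiltonian in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a three-dimensional Bose gas with a fixed repulsive interaction, which starts in its grand canonical ground state and is then stirred by a localized external potential. We prove that, on the scale of the healing length, its one-particle density matrix converges to the solution of the Gross--Pitaevskii equation with nonzero boundary condition at infinity. The density tends to zero and the volume to infinity with no relation between the two, so the thermodynamic limit may be taken first. We also derive the Hamiltonian of this equation, the Ginzburg--Landau functional, from the energy measured above the exact ground state. The proof compares the state with a copy of itself from which the disturbance has been removed by a local Gaussian channel.
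\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the theory of superfluids, the cubic nonlinear Schr\"odinger equation (NLS) appears as the Gross--Pitaevskii (GP) equation
\begin{equation}\label{eq:GP}
i\p_t\phi=-\Delta\phi+\mu(|\phi|^2-1)\phi+W\phi,\qquad \phi:\R\times\R^3\to\C,\qquad \phi\to1\ \text{ as }|x|\to\infty .
\end{equation}
Here $\mu=8\pi a$, where $a$ is the scattering length of the interaction, and $W(t,x)$ is an external potential. Gross \cite{Gross} and Pitaevskii \cite{Pit} proposed this equation for an infinitely extended dilute Bose gas. With respect to the symplectic form $2\im\int\bar fg$, it is the Hamiltonian equation of $\Hc(\phi)+\int W|\phi|^2$, where
\begin{equation}\label{eq:GL}
\Hc(\phi)\coloneqq\int\Big(|\nabla\phi|^2+\frac\mu2(|\phi|^2-1)^2\Big)
\end{equation}
is the Ginzburg--Landau functional. The boundary condition is essential: sound waves, vortex rings and the wake of an obstacle all live on a background of positive density.

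The derivation of the NLS from interacting bosons has a long history. Erd\"os, Schlein and Yau \cite{ESY07,ESY10} obtained the three-dimensional equation, with the correct coupling constant, from the BBGKY hierarchy; see also \cite{KM,CHPS}. Quantitative proofs are due to Pickl \cite{Pickl}, Benedikter, de Oliveira and Schlein \cite{BdOS}, and Brennecke and Schlein \cite{BS}, and the fluctuations were described in \cite{COS}. Mendelson, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani \cite{MNPRS} asked where the Hamiltonian structure of the NLS comes from. They obtained its Poisson bracket and its Hamiltonian from a Lie--Poisson structure on density matrix hierarchies. All of these works concern solutions of finite mass. In the GP scaling, this means that the size of the whole gas is comparable to its healing length.

Less is known about the dynamics of an extended gas. Deckert, Fr\"ohlich, Pickl and Pizzo \cite{DFPP} and Petrat, Pickl and Soffer \cite{PPS} treat a dense gas with weak mean-field interaction, in a volume bounded by a power of the density. The preprint \cite{iter} studies the Hartree dynamics of such a gas in an iterated limit. For the dilute gas in the thermodynamic limit, the results known to us are static. They concern the ground state energy \cite{Dyson,LY,FS} and condensation on scales at or somewhat above the healing length \cite{LS,Fournais}. Condensation in the ground state of the dilute hard-sphere gas has recently been announced in \cite{OAI}.

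There are three obstacles to a dynamical theory. First, the energy of a localized disturbance does not grow with the volume, whereas every expansion of the ground state energy has an error proportional to the volume. In the thermodynamic limit, the error is infinitely larger than the quantity of interest. Second, one cannot simply localize the energy estimate, because the energy current is not bounded by the energy density. Third, the ground state has a definite particle number and therefore no phase, so there is no classical field around which to expand it. We are led to the following questions.

\begin{ques}\label{q:ham}
Is the functional \eqref{eq:GL} the limit of the many-body energy measured above the exact ground state energy, however large the volume?
\end{ques}

\begin{ques}\label{q:dyn}
If the ground state of a dilute Bose gas is disturbed by a localized external potential, is the response given by \eqref{eq:GP}, even when the thermodynamic limit is taken before the low-density limit?
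\end{ques}

We answer both questions affirmatively, in Theorems \ref{thm:ham} and \ref{thm:main} respectively. To our knowledge, no derivation of \eqref{eq:GP} from the many-body Schr\"odinger equation in the thermodynamic limit was previously available.

The main new step is a way of using the ground state energy without knowing it. Given a state that locally resembles a field $\phi$, we apply a Gaussian quantum channel which removes the disturbance and replaces a fraction of the local fluctuations by fresh, correctly correlated pairs. The resulting state has energy at least that of the ground state. In the difference of the two energies all extensive terms cancel, and what remains is a local coercivity estimate. Conservation of the total energy then controls the local energy, and the energy current never appears.

Several ingredients are borrowed. We use the relative energy method in the tradition of Dafermos \cite{Daf} and Yau \cite{Yau}. The pair correction in our Gr\"onwall functionals goes back to Pickl \cite{Pickl}, and the form of the pair kernel to \cite{ESY10,BdOS}. Squares are completed as in \cite{BFS,BBCO}. The simplest of our channels is the localization of states in Fock space, see \cite{Lewin}. The principle of testing a ground state against its local modifications is classical \cite{BKR}. The static input is taken from Dyson \cite{Dyson}, Lieb and Yngvason \cite{LY}, and Lieb and Seiringer \cite{LS}.

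\begin{remark}
We neither assume nor prove Bose--Einstein condensation in the thermodynamic limit. Condensation on bounded multiples of the healing length is enough.
\end{remark}

\begin{remark}
Our results are for zero temperature, bounded interactions and bounded macroscopic times. The particle number is the one selected by the chemical potential. We do not treat hard cores or an arbitrarily prescribed particle number.
\end{remark}

\section{Statements of main results and blueprint of proofs}\label{sec:main}

\subsection{The many-body system}
Let $V:\R^3\to[0,\infty)$ be bounded, radial and compactly supported, and bounded below by a positive constant near the origin. Let $f=1-\omega$ solve
\begin{equation}
-2\Delta f+Vf=0,\qquad f\to1\text{ at infinity},\qquad\text{so that}\quad \mu\coloneqq\int Vf=8\pi a .
\end{equation}
We consider bosons with pair potential $V$ in a periodic box, at chemical potential $\mu\varrho$. For small $\varrho$, their density is asymptotic to $\varrho$. Set $\ep\coloneqq\sqrt\varrho$, and measure lengths in units of the healing length $\ep^{-1}$ and times in units of $\ep^{-2}$. In these units the box is $\Lambda=\R^3/L\Z^3$, and there are about $\ep^{-1}$ particles per unit volume. The thermodynamic limit is $L\to\infty$ at fixed $\ep$.

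On the bosonic Fock space $\F$ over $L^2(\Lambda)$, let $\psi_x$ be $\sqrt\ep$ times the annihilation operator, so that $[\psi_x,\psi_y^*]=\ep\delta(x-y)$. With $v\coloneqq\ep^{-3}V(\cdot/\ep)$, define
\begin{equation}\label{eq:H}
H\coloneqq\int\nabla\psi_x^*\cdot\nabla\psi_x\,dx+\frac12\iint v(x-y)\psi_x^*\psi_y^*\psi_y\psi_x\,dx\,dy-\mu\int\psi_x^*\psi_x\,dx .
\end{equation}
On the $N$-particle sector, $\ep^{-1}H=\sum_i(-\Delta_i-\mu)+\sum_{i<j}\ep^{-2}V((x_i-x_j)/\ep)$. The Schr\"odinger equation in the presence of a real external potential $W$ is
\begin{equation}\label{eq:Sch}
i\ep\,\p_t\Psi=\Big(H+\int W(t,x)\psi_x^*\psi_x\,dx\Big)\Psi .
\end{equation}

A \emph{state} is a unit vector $\Psi\in\F\otimes\mathcal K$ of finite energy. The auxiliary Hilbert space $\mathcal K$ only serves to include mixed states. We write $\ev X=\ip{\Psi}{X\Psi}$ and define the \emph{excess energy}
\begin{equation}
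\sE(\Psi)\coloneqq\ev H-e_0\ge0,\qquad e_0\coloneqq\inf\operatorname{spec}H .
\end{equation}
By Lemma \ref{lem:super}, the infimum is attained in some $N$-particle sector. The \emph{ground state} $\Psi_0$ is the positive ground state of any such sector. It is unique in its sector, hence translation invariant. The one-particle density matrix of a state is the operator with kernel $\gamma(x,y)=\ev{\psi_y^*\psi_x}$, and $\Nn_Q$ is the number of particles in a set $Q$.

\subsection{The dynamics of the disturbed ground state}
Fix \emph{any} sequence $(\ep_j,L_j)$ with $\ep_j\to0$ and $L_j\to\infty$. Let $W\in C^\infty(\R\times\R^3;\R)$ have compact support in $[-T,T]\times\R^3$ for every $T$. For large $j$, we regard $W$ and bounded subsets of $\R^3$ as living on $\Lambda$. Equation \eqref{eq:GP} is globally well posed in $1+\Sc(\R^3)$, see Appendix \ref{app:GP}. Our first result answers Question \ref{q:dyn}.

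\begin{thm}[GP dynamics in the thermodynamic limit]\label{thm:main}
Let $\Psi_j(t)$ solve \eqref{eq:Sch} with the ground state as initial datum, and let $\gamma_j(t)$ be its one-particle density matrix. Let $\phi$ solve \eqref{eq:GP} with $\phi(0)\equiv1$. Then for every cube $Q\subset\R^3$, uniformly on compact time intervals,
\begin{gather}
\Tr\Big|1_Q\big(\gamma_j(t)-|\phi(t)\rangle\langle\phi(t)|\big)1_Q\Big|\to0,\label{eq:main1}\\
\Big\langle\,\big|\ep_j\Nn_Q-\|\phi(t)\|^2_{L^2(Q)}\big|\,\Big\rangle_{\Psi_j(t)}\to0,\qquad \sE(\Psi_j(t))\to\Hc(\phi(t)).\label{eq:main2}
\end{gather}
\end{thm}

Since the sequence is arbitrary, the errors in particular vanish in the iterated limit $\lim_{\ep\to0}\limsup_{L\to\infty}$. No smallness is required of $V$ or $W$.

\begin{remark}
Replace $W$ by $\lambda W$ and let $\lambda\to0$ after the limit in Theorem \ref{thm:main}. Linearizing \eqref{eq:GP}, one finds that the density response $\lambda^{-1}(|\phi|^2-1)$ has the limiting Fourier transform
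\[
-2|p|^2\int_0^t\frac{\sin((t-s)\Omega(p))}{\Omega(p)}\,\widehat W(s,p)\,ds,\qquad \Omega(p)=\sqrt{|p|^4+16\pi a|p|^2}.
\]
In this order of limits, the infinite gas therefore carries sound with Bogoliubov's dispersion relation.
\end{remark}

\subsection{The Hamiltonian}
We say that a sequence of states $\Psi_j$ \emph{condenses to} $\phi$ if
\[
\int_Q\|(\psi_x-\phi(x))\Psi_j\|^2dx\to0\qquad\text{for every cube }Q .
\]
Our second result answers Question \ref{q:ham} and extends the dynamics to general data.

\begin{thm}[The Hamiltonian and its flow]\label{thm:ham}
Let $\phi_0\in1+\Sc(\R^3)$.
\begin{enumerate}[(i)]
\item If $\Psi_j$ condenses to $\phi_0$, then $\liminf\sE(\Psi_j)\ge\Hc(\phi_0)$.
\item There are states $\Psi_j$ that condense to $\phi_0$ and satisfy $\sE(\Psi_j)\to\Hc(\phi_0)$.
\item For any states as in (ii), let $\Psi_j(t)$ solve \eqref{eq:Sch}, and let $\phi$ solve \eqref{eq:GP} with datum $\phi_0$. Then $\Psi_j(t)$ condenses to $\phi(t)$ and $\sE(\Psi_j(t))\to\Hc(\phi(t))$, uniformly on compact time intervals.
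\end{enumerate}
\end{thm}

\begin{remark}
On local one-body observables, the Poisson bracket passes to the limit as in \cite{MNPRS}. If $B_1,B_2$ are bounded self-adjoint operators on $L^2(Q)$, then $(i\ep)^{-1}[\ep\, d\Gamma(B_1),\ep\, d\Gamma(B_2)]=\ep\, d\Gamma(-i[B_1,B_2])$. By \eqref{eq:main1}, its expectation converges to $2\im\ip{B_1\phi}{B_2\phi}$, which is the bracket of $\ip\phi{B_1\phi}$ and $\ip\phi{B_2\phi}$. In infinite volume, the difficulty lies in the Hamiltonian.
\end{remark}

\subsection{A stability estimate that is uniform in the volume}
Both theorems rest on one quantitative estimate. Fix $C_0\ge1$ and $T>0$.

\begin{mydef}
A \emph{weight} is a smooth function $\chi:\Lambda\to(0,\frac12]$ with $|\p^\alpha\chi|\le C_0\chi$ for $|\alpha|\le4$. We write $|\chi|\coloneqq\int_\Lambda\chi$. A smooth function on $\Lambda$, or on $[-T,T]\times\Lambda$, is \emph{dominated} by $\chi$ if it and its derivatives of order at most four are bounded by $C_0\chi$.
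\end{mydef}

For a smooth function $\phi$ on $\Lambda$, define $\Hc(\phi)$ by \eqref{eq:GL} with the integral taken over $\Lambda$, and put $\Hc'(\phi)\coloneqq-\Delta\phi+\mu(|\phi|^2-1)\phi$. Given a state $\Psi$, set
\[
b_x\coloneqq\psi_x-\phi(x),\qquad u(x)\coloneqq\ev{b_x}.
\]
The \emph{local depletion} and the \emph{relative Hamiltonian} are
\begin{equation}
\sD(\Psi|\phi)\coloneqq\int\chi(x)\|b_x\Psi\|^2dx,\qquad \sR(\Psi|\phi)\coloneqq\sE(\Psi)-\Hc(\phi)-2\re\ip{\Hc'(\phi)}{u}.
\end{equation}
Note that $\sD$ is weighted, while $\sR$ contains the energy of the whole gas.

\begin{thm}[Stability]\label{thm:stab}
There are $C,\ep_0>0$, depending only on $V,C_0,T$, with the following property. Let $\ep\le\ep_0$, $L\ge20$ and $0\le\delta\le1$, and let $\chi$ be a weight. Suppose that $\phi-1$ and $W$ are dominated by $\chi$ on $[-T,T]\times\Lambda$, and that
\begin{equation}\label{eq:approx}
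i\p_t\phi=\Hc'(\phi)+W\phi+\sigma,\qquad |\p_x^\alpha\sigma|\le\delta\chi\quad(|\alpha|\le2).
\end{equation}
Let $\Psi(t)$ solve \eqref{eq:Sch} with $\sE(\Psi(0))\le C_0|\chi|$. Then $\sD(t)=\sD(\Psi(t)|\phi(t))$ and $\sR(t)=\sR(\Psi(t)|\phi(t))$ satisfy
\begin{equation}
\sup_{|t|\le T}\big(\sD(t)+|\sR(t)|\big)\le C\Big(\sD(0)+|\sR(0)|+(\ep^{1/7}+\delta)|\chi|\Big).
\end{equation}
\end{thm}

For an integrable weight, the error does not depend on the volume. For $\chi\equiv\frac12$, the theorem is an estimate per unit volume, valid for any smooth bounded solution.

The proof has two parts. The channel described in the introduction shows that $\sR$ controls the local kinetic and interaction energies of the fluctuations, up to a multiple of $\sD$. These energies in turn control the error in the linearized GP equation for $u$, and hence the time derivatives of $\sD$ and $\sR$.

To apply Theorem \ref{thm:stab} to the ground state, we must give that state a phase. We embed it, as one particle-number component, in a superposition of about $2M$ sectors. The superposition has phase variance $O(M^{-2})$, while the ground state has relative weight of order $M^{-1}$ in it. The estimate for the superposition therefore descends to the ground state with an error $O(M^{-1})$.

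\subsection{Organization of the paper}
Section \ref{sec:not} collects notation. Section \ref{sec:pre} contains the construction of comparison states and the local a priori bounds. In Section \ref{sec:rel} we prove the coercivity of the relative Hamiltonian, and in Section \ref{sec:flow} we deduce Theorem \ref{thm:stab}. Section \ref{sec:gs} treats the ground state and completes the proofs of Theorems \ref{thm:ham} and \ref{thm:main}. Two standard facts are proved in the appendices.

\section{Notation}\label{sec:not}

Inner products are linear in the second entry. We write $\psi^*(h)=\int h(y)\psi_y^*\,dy$, and $\psi(h)$ for its adjoint; the same notation is used for other fields. For a kernel $m$, we put $m_x=m(x,\cdot)$ and $\nabla m_x=\nabla_xm(x,\cdot)$. In double integrals, the functions $v,f_\ep,\omega_\ep,\kappa$ are evaluated at $x-y$.

In Sections \ref{sec:pre}--\ref{sec:flow}, $\ep$ is small, $L\ge20$, and implicit constants depend only on $V,C_0,T$. We use without comment that $\chi(y)\lesssim\chi(x)$ for $|x-y|\le20$.

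\begin{center}\small
\begin{tabular}{ll}
\textbf{Symbol}&\textbf{Definition}\\\hline
$f_\ep,\ \omega_\ep$&$f(\cdot/\ep),\ \omega(\cdot/\ep)$\\
$r,\ \er$&the length $\ep^{2/7}$ and the error $\ep^{1/7}|\chi|$\\
$\kappa,\ I$&the correlation kernel and its kinetic energy, \eqref{eq:kappa} and \eqref{eq:I}\\
$Q_x$&the cube of side $10$ centered at $x$\\
$\sn_x$&$\int_{|y-x|\le2}b_y^*b_y\,dy$\\
$\Pi$&the pair functional, \eqref{eq:Pi}\\
$\sK,\ \sJ$&the local relative kinetic and interaction energies, \eqref{eq:KJ}
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:pre}

\subsection{The correlation kernel}
We have $0\le\omega\lesssim(1+|x|)^{-1}$ and $|\nabla\omega|\lesssim(1+|x|)^{-2}$, and $\omega=a/|x|$ for large $|x|$. Let $\eta$ be a smooth radial cutoff with $0\le\eta\le1$, equal to $1$ for $|x|\le\frac12$ and to $0$ for $|x|\ge1$. Define
\begin{equation}\label{eq:kappa}
\kappa\coloneqq\ep^{-1}\omega_\ep\,\eta(\cdot/r),\qquad r\coloneqq\ep^{2/7}.
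\end{equation}
Then $\kappa$ is even and supported in $|x|\le r$, and
\begin{equation}\label{eq:keq}
\ep\kappa=\omega_\ep\ \text{ on }\supp v,\qquad -2\Delta\kappa=vf_\ep-U,\qquad |U|\lesssim r^{-3}1_{|x|\le r}.
\end{equation}
Moreover $\kappa\lesssim(\ep+|x|)^{-1}$ and $|\nabla\kappa|\lesssim(\ep+|x|)^{-2}$. Thus $\|\kappa\|_1\lesssim r^2$, $\|\kappa\|_2^2\lesssim r$ and $\|\nabla\kappa\|_1\lesssim r$. Multiplying the equation in \eqref{eq:keq} by $\ep\kappa$ gives
\begin{equation}\label{eq:I}
\ep\|\nabla\kappa\|_2^2=I+O(\ep/r),\qquad I\coloneqq\frac12\int Vf\omega,\qquad 2I+\int Vf^2=\mu .
\end{equation}
We also have $\ep\int(|x||\nabla\kappa|^2+\kappa|\nabla\kappa|+\kappa^2)\lesssim\ep\log\ep^{-1}$. Consequently, if $|g|+|\nabla g|\lesssim p(x)$ for $|x-y|\le1$, then
\begin{equation}\label{eq:gradk}
\ep\int\big|\nabla_x\big(\kappa(x-y)g(x,y)\big)\big|^2dy=I|g(x,x)|^2+O(\ep^{5/7}p(x)^2).
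\end{equation}

\subsection{Comparison states}
Let $e_x$ be the field on a second copy of $\F$, normalized like $\psi_x$, and let $\Omega$ be its vacuum. For a state $\Psi$, put $\Xi\coloneqq\Psi\otimes\Omega$. Given a weight $\chi$, let
\[
c\coloneqq\sqrt{1-\chi},\qquad s\coloneqq\sqrt\chi .
\]

\begin{lemma}[Gaussian channel]\label{lem:chan}
Let $\theta\in H^1(\Lambda)$ and $\beta,\beta'\in H^1(\Lambda^2)$. Suppose that $c(x)\beta(y,x)+s(x)\beta'(y,x)$ is symmetric in $x$ and $y$. Define
\[
A_x\coloneqq\theta(x)+c(x)\psi_x+s(x)e_x+\psi^*(\beta_x)+e^*(\beta'_x).
\]
Then there is a unit vector $\tl\Psi\in\F\otimes\mathcal K'$ such that $\ip{P(\psi)\tl\Psi}{P'(\psi)\tl\Psi}=\ip{P(A)\Xi}{P'(A)\Xi}$ for all polynomials $P,P'$ of degree at most two in the annihilation operators. In particular, the energy of $\tl\Psi$ is
\begin{equation}\label{eq:HA}
H[A]\coloneqq\int\|\nabla A_x\Xi\|^2+\frac12\iint v\,\|A_xA_y\Xi\|^2-\mu\int\|A_x\Xi\|^2,
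\end{equation}
and $H[A]\ge e_0$.
\end{lemma}

\begin{proof}
The symmetry assumption says that $[A_x,A_y]=0$. The operator with kernel $\ep^{-1}[A_x,A_y^*]$ is $1-G^2$, where $G\coloneqq(\beta\beta^*+\beta'\beta'^*)^{1/2}$. Take a third field $e'$ in its vacuum, and put $\hat A\coloneqq A+Ge'$. Then $\hat A$ satisfies the same commutation relations as $\psi$. Since $e'$ annihilates its vacuum, it does not contribute to the stated correlations.

Each $\hat A(h)+\hat A^*(h)$ is a Fock field operator plus a constant. Hence $\hat A$ and the vector $\Xi\otimes\Omega$ define a regular state on the Weyl algebra over $L^2(\Lambda)$. Its expected particle number $\ep^{-1}\int\|A_x\Xi\|^2$ is finite. A regular state with finite expected particle number is given by a density matrix on Fock space \cite[Theorem 5.2.14]{BR}. We take $\tl\Psi$ to be a purification of this density matrix.
\end{proof}

\subsection{Local a priori bounds}

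\begin{lemma}\label{lem:apriori}
Every state satisfies
\begin{equation}\label{eq:apriori}
\int\chi\|\nabla\psi_x\Psi\|^2+\iint\chi(x)v\,\|\psi_x\psi_y\Psi\|^2+\int\chi(x)\ev{(\ep\Nn_{Q_x})^2}\lesssim\sE(\Psi)+|\chi| .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:chan} with $\theta=\beta=\beta'=0$. We have
\begin{equation}\label{eq:IMS}
\int\|\nabla(c\psi_x)\Psi\|^2=\int c^2\|\nabla\psi_x\Psi\|^2-\int c\,\Delta c\,\|\psi_x\Psi\|^2,
\end{equation}
as well as $|\Delta c|\lesssim\chi$ and $c(x)^2c(y)^2\le1-\chi(x)$. The inequality $H[A]\ge e_0$ therefore bounds the first two terms in \eqref{eq:apriori} by $C(\sE+\int\chi\|\psi_x\Psi\|^2)$. By Lemma \ref{lem:super},
\[
\ev{(\ep\Nn_{Q_z})^2}\lesssim\ep^2+\int_{Q_z}\|\nabla\psi_x\Psi\|^2+\iint_{Q_z\times Q_z}v\,\|\psi_x\psi_y\Psi\|^2 .
\]
Multiply by $\chi(z)$ and integrate. The third term $S$ in \eqref{eq:apriori} then satisfies $S\lesssim\sE+|\chi|+\int\chi\|\psi_x\Psi\|^2$. Finally,
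\begin{equation}\label{eq:mass}
\int\chi\|\psi_x\Psi\|^2\lesssim(|\chi|S)^{1/2},
\end{equation}
so this term can be absorbed.
\end{proof}

Suppose now that $\sE(\Psi)\lesssim|\chi|$ and $|\phi|\lesssim1$. We expand $b=\psi-\phi$ and use $\iint_{Q\times Q}\|\psi_x\psi_y\Psi\|^2\le\ev{(\ep\Nn_Q)^2}$. This gives
\begin{equation}\label{eq:bounds}
\sD+\int\chi\ev{(1+\sn_x)^2}+\iint\chi(x)\big(v+1_{|x-y|\le3}\big)\Big(\|b_xb_y\Psi\|^2+\|\psi_xb_y\Psi\|^2+\|\psi_x\psi_y\Psi\|^2\Big)\lesssim|\chi| .
\end{equation}
We will also use that, for $h$ supported in a set $B$ and any vector $\Phi$,
\begin{equation}\label{eq:create}
\|b^*(h)\Phi\|^2=\|b(h)\Phi\|^2+\ep\|h\|_2^2\|\Phi\|^2\le\|h\|_2^2\Big(\int_B\|b_y\Phi\|^2dy+\ep\|\Phi\|^2\Big).
\end{equation}

\subsection{Pair terms}
For a function $h$ on $\Lambda$, define
\begin{equation}\label{eq:Pi}
\Pi(h)\coloneqq\iint vf_\ep\,h(x)\ev{b_xb_y}.
\end{equation}
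This quantity is not small, and it will always have to cancel.

\begin{lemma}\label{lem:pair}
Assume \eqref{eq:bounds}. Let $g_0,g_1,g_2$ be kernels, with $g_1$ vector valued, such that
\[
|g_0|+|\nabla g_0|+|g_1|+|\nabla g_1|+|g_2|\lesssim\chi(x)\qquad\text{for }|x-y|\le1 .
\]
Put $h(x)=g_0(x,x)$. Then
\begin{align}
\iint(\nabla\kappa\cdot g_1+\kappa g_2)\ev{b_xb_y}&=O(\er),\label{eq:p1}\\
\iint vf_\ep\,g_0\ev{b_xb_y}&=\Pi(h)+O(\er),\label{eq:p2}\\
-2\iint\Delta\kappa\,g_0\ev{b_xb_y}&=\Pi(h)+O(\sD+\er).\label{eq:p3}
\end{align}
\end{lemma}

\begin{proof}
Let $|m(x,y)|\le\chi(x)m_0(x-y)$, with $m_0$ supported in the unit ball. By the identity in \eqref{eq:create} and Young's inequality,
\begin{equation}\label{eq:kernel}
\Big|\iint m\ev{b_xb_y}\Big|\le\int\|b_x\Psi\|\,\|b^*(\ol{m_x})\Psi\|\lesssim\|m_0\|_1\sD+\big(\ep\|m_0\|_2^2\,|\chi|\,\sD\big)^{1/2}.
\end{equation}
Since $\nabla\kappa$ is odd and $\ev{b_xb_y}$ is symmetric, we may replace $g_1$ by $\frac12(g_1(x,y)-g_1(y,x))=O(|x-y|\chi)$. Thus \eqref{eq:kernel} with $m_0=C|x|^{-1}1_{|x|\le r}$ and the bound $\sD\lesssim|\chi|$ give \eqref{eq:p1}.

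On the support of $v$ we have $g_0-h(x)=O(\ep\chi)$. Also $\iint\chi v|\ev{b_xb_y}|\lesssim|\chi|$ by \eqref{eq:bounds}. This gives \eqref{eq:p2}.

For \eqref{eq:p3}, use \eqref{eq:keq}. By \eqref{eq:kernel}, the term containing $U$ is $O(\sD+\ep r^{-3}|\chi|)$, and $\ep r^{-3}=\ep^{1/7}$.
\end{proof}

\section{The relative Hamiltonian}\label{sec:rel}

Let $\phi-1$ be dominated by $\chi$. We subtract the short-range correlations of the condensate by setting
\[
k(x,y)\coloneqq\kappa(x-y)\phi(x)\phi(y),\qquad d_x\coloneqq b_x+b^*(k_x),
\]
and
\begin{equation}\label{eq:Y}
Y_{xy}\coloneqq\psi_x\psi_y-f_\ep\phi(x)\phi(y)=b_xb_y+\omega_\ep\phi(x)\phi(y)+\phi(x)b_y+\phi(y)b_x .
\end{equation}
The local relative kinetic and interaction energies are
\begin{equation}\label{eq:KJ}
\sK\coloneqq\int\chi\|\nabla d_x\Psi\|^2,\qquad \sJ\coloneqq\iint\chi(x)v\,\|Y_{xy}\Psi\|^2 .
\end{equation}
The next proposition is the core of the paper. It says that the condensate can be changed from $\phi$ to any other profile, at the price predicted by $\Hc$, while a definite part of the local relative energy is extracted.

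\begin{prop}[Change of condensate]\label{prop:surgery}
Let $\phi-1$ and $\tl\phi-1$ be dominated by $\chi$, and let $\Psi$ be a state with $\sE(\Psi)\le C_0|\chi|$. Let $\sD,\sK,\sJ$ refer to $(\Psi,\phi)$. Then there is a state $\tl\Psi$ such that
\begin{equation}\label{eq:surgery}
\sR(\tl\Psi|\tl\phi)\le\sR(\Psi|\phi)-\sK-\tfrac14\sJ+C(\sD+\er),\qquad \sD(\tl\Psi|\tl\phi)\le C(\sD+\er).
\end{equation}
In particular,
\begin{equation}\label{eq:coercive}
\sK+\tfrac14\sJ\le\sR(\Psi|\phi)+C(\sD+\er).
\end{equation}
\end{prop}

\begin{proof}
The bound \eqref{eq:coercive} is the case $\tl\phi\equiv1$ of \eqref{eq:surgery}, since $\sR(\tl\Psi|1)=\sE(\tl\Psi)\ge0$.

We prove \eqref{eq:surgery}. We write $\phi_x,c_x$ for $\phi(x),c(x)$, and $X\approx X'$ for $X=X'+O(\sD+\er)$. The functions $c-1$, $\phi-1$, $\tl\phi-1$ and their derivatives are $O(\chi)$. This is what localizes all the errors below.

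\smallskip\noindent\emph{Step 1: the channel.} Let $\tl k(x,y)\coloneqq\kappa(x-y)\tl\phi_x\tl\phi_y$, and define
\[
\beta(x,y)\coloneqq c_xk(x,y)-\tl k(x,y)c_y,\qquad \beta'(x,y)\coloneqq-\tl k(x,y)s_y,
\]
\[
C_x\coloneqq b^*(\beta_x)+e^*(\beta'_x),\qquad B_x\coloneqq c_xb_x+s_xe_x+C_x,\qquad A_x\coloneqq\tl\phi_x+B_x .
\]
Thus we strip off the correlations belonging to $\phi$, mix the result with the vacuum, and insert the correlations belonging to $\tl\phi$. Since $c^2+s^2=1$,
\begin{equation}\label{eq:contr}
c_x\beta(y,x)+s_x\beta'(y,x)=c_xc_yk(x,y)-\tl k(x,y),
\end{equation}
which is symmetric. Let $\tl\Psi$ be given by Lemma \ref{lem:chan}.

We have $\beta=\kappa g$ with $g=c_x\phi_x\phi_y-c_y\tl\phi_x\tl\phi_y$. The kernel $g$ and its derivatives are $O(\chi)$, and $g(x,x)=c(\phi^2-\tl\phi^2)$. In particular,
\begin{equation}\label{eq:beta}
\|\beta_x\|_2^2\lesssim r\chi(x)^2,\qquad \|\beta'_x\|_2^2\lesssim r\chi(x).
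\end{equation}
By \eqref{eq:create} and \eqref{eq:bounds},
\[
\int\chi^{-1}\|b^*(\beta_x)\Psi\|^2+\int\|e^*(\beta_x')\Xi\|^2\lesssim r|\chi| .
\]
This proves the second inequality in \eqref{eq:surgery}. It also shows that $\tl u(x)\coloneqq\ip\Xi{B_x\Xi}$ satisfies $\|\tl u-cu\|_1\lesssim\er$. We now compare the three terms of $H[A]$ with those of $\ev H$.

\smallskip\noindent\emph{Step 2: the mass.} The vector $e^*(\beta_x')\Xi$ is orthogonal to the other terms in $B_x\Xi$. Hence the preceding bound gives $\int(\|B_x\Xi\|^2-\|b_x\Psi\|^2)\approx0$, and
\begin{equation}\label{eq:step2}
\int\big(\|A_x\Xi\|^2-\|\psi_x\Psi\|^2\big)\approx\int\big(|\tl\phi|^2-|\phi|^2\big)+2\re\big(\ip{\tl\phi}{\tl u}-\ip\phi u\big).
\end{equation}

\smallskip\noindent\emph{Step 3: the kinetic energy.} By the identity in \eqref{eq:create} and an integration by parts,
\begin{multline*}
\int\|\nabla B_x\Xi\|^2=\int\|\nabla(c_xb_x)\Psi\|^2-2\re\iint c_x\ol{\Delta_x\beta}\,\ev{b_xb_y}\\
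+\int\|b(\nabla\beta_x)\Psi\|^2+\ep\iint\big(|\nabla_x\beta|^2+|\nabla_x\beta'|^2\big).
\end{multline*}
We treat the first term as in \eqref{eq:IMS}, the second by Lemma \ref{lem:pair}, and the last by \eqref{eq:gradk}. The third is $O(r^2\sD)$, because $\|\nabla\kappa\|_1\lesssim r$. We obtain
\begin{multline*}
\int\big(\|\nabla B_x\Xi\|^2-\|\nabla b_x\Psi\|^2\big)\approx-\int\chi\|\nabla b_x\Psi\|^2+\re\Pi\big(c^2(\ol{\phi^2}-\ol{\tl\phi^2})\big)\\
+I\int\big(c^2|\phi^2-\tl\phi^2|^2+\chi|\tl\phi|^4\big).
\end{multline*}
The same computation applied to $\sK$ gives
\[
\sK\approx\int\chi\|\nabla b_x\Psi\|^2+\re\Pi\big(\chi\ol{\phi^2}\big)+I\int\chi|\phi|^4 .
\]
Put $h\coloneqq\ol{\phi^2}-c^2\ol{\tl\phi^2}$ and $w\coloneqq c^2\re(\phi^2\ol{\tl\phi^2})$. Combining the last two displays and adding the condensate terms, we find
\begin{multline}\label{eq:step3}
\int\big(\|\nabla A_x\Xi\|^2-\|\nabla\psi_x\Psi\|^2\big)\approx\int\big(|\nabla\tl\phi|^2-|\nabla\phi|^2\big)+2\re\big(\ip{-\Delta\tl\phi}{\tl u}-\ip{-\Delta\phi}u\big)\\
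-\sK+\re\Pi(h)+I\int\big(|\phi|^4+|\tl\phi|^4-2w\big).
\end{multline}

\smallskip\noindent\emph{Step 4: the interaction.} Let $x-y\in\supp v$ and $\tl Y_{xy}\coloneqq A_xA_y-f_\ep\tl\phi_x\tl\phi_y$. We normal order $B_xB_y$. The resulting commutator is $\ep$ times \eqref{eq:contr}, and $\ep\kappa=\omega_\ep$. Hence, on the vector $\Xi$,
\begin{equation}\label{eq:Ytilde}
\tl Y_{xy}=c_xc_y\big(b_xb_y+\omega_\ep\phi_x\phi_y\big)+\tl\phi_xc_yb_y+\tl\phi_yc_xb_x+R_{xy},
\end{equation}
where
\[
R_{xy}\coloneqq C_x(\tl\phi_y+c_yb_y)+C_y(\tl\phi_x+c_xb_x)+C_xC_y .
\]
Write $R=R^0+R^1$, where $R^0$ collects the terms that contain no $e^*$. Then $R^1\Xi$ is orthogonal to $(\F\otimes\mathcal K)\otimes\Omega$. By \eqref{eq:create} and \eqref{eq:beta},
\[
\frac{\|R^0_{xy}\Xi\|^2}{\chi(x)}+\|R^1_{xy}\Xi\|^2\lesssim r\chi(x)\Big(\ev{(1+\sn_x)^2}+\sum_{z\in\{x,y\}}\Big(\|b_z\Psi\|^2+\int_{|z'-z|\le2}\|b_{z'}b_z\Psi\|^2dz'\Big)\Big).
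\]
Therefore \eqref{eq:bounds} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Rbound}
\iint v\Big(\frac{\|R^0_{xy}\Xi\|^2}{\chi(x)}+\|R^1_{xy}\Xi\|^2\Big)\lesssim r|\chi|,\qquad \iint v\,|\ip\Xi{R_{xy}\Xi}|\lesssim r^{1/2}|\chi|=\er .
\end{equation}

We expand $\frac12v\|(f_\ep\tl\phi_x\tl\phi_y+\tl Y_{xy})\Xi\|^2-\frac12v\|(f_\ep\phi_x\phi_y+Y_{xy})\Psi\|^2$ and consider the terms of degree two, one and zero in $\tl Y$ and $Y$.

For the quadratic terms, \eqref{eq:Y} and \eqref{eq:Ytilde} give $\tl Y=c_xc_yY+Z+R^1$, with
\[
Z_{xy}\coloneqq c_y(\tl\phi_x-c_x\phi_x)b_y+c_x(\tl\phi_y-c_y\phi_y)b_x+R^0_{xy}.
\]
The coefficients of $b_x$ and $b_y$ are $O(\chi)$. We use $\|X+X'\|^2\le(1+\frac\chi2)\|X\|^2+(1+\frac2\chi)\|X'\|^2$ and $(1+\frac{\chi_x}2)c_x^2c_y^2\le1-\frac{\chi_x}2$. Together with \eqref{eq:Rbound}, this yields
\begin{equation}\label{eq:step4a}
\frac12\iint v\big(\|\tl Y_{xy}\Xi\|^2-\|Y_{xy}\Psi\|^2\big)\le-\frac14\sJ+C(\sD+\er).
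\end{equation}

For the linear terms, we insert \eqref{eq:Y} and \eqref{eq:Ytilde} and discard $R$ by \eqref{eq:Rbound}. The remainder is
\[
\re\iint vf_\ep\Big(\big(c_xc_y\ol{\tl\phi_x\tl\phi_y}-\ol{\phi_x\phi_y}\big)\big(\ev{b_xb_y}+\omega_\ep\phi_x\phi_y\big)+2\big(c_x|\tl\phi_y|^2\ol{\tl\phi_x}-|\phi_y|^2\ol{\phi_x}\big)u(x)\Big).
\]
Both differences in this expression are $O(\chi)$, as are their derivatives. We may therefore replace $y$ by $x$ in the smooth coefficients, using \eqref{eq:p2} for the pair term. The linear terms are thus
\begin{equation}\label{eq:step4b}
\approx-\re\Pi(h)+2I\int\big(w-|\phi|^4\big)+2\mu\re\big(\ip{|\tl\phi|^2\tl\phi}{\tl u}-\ip{|\phi|^2\phi}u\big).
\end{equation}
Similarly, the terms of degree zero are
\begin{equation}\label{eq:step4c}
\approx\frac12\Big(\int Vf^2\Big)\int\big(|\tl\phi|^4-|\phi|^4\big).
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.} Add \eqref{eq:step3}, \eqref{eq:step4a}, \eqref{eq:step4b}, \eqref{eq:step4c} and $-\mu$ times \eqref{eq:step2}. The terms containing $\Pi(h)$ and $w$ cancel. By \eqref{eq:I}, the coefficient of $\int(|\tl\phi|^4-|\phi|^4)$ is $I+\frac12\int Vf^2=\frac\mu2$. Hence
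\[
H[A]-\ev H\le\Hc(\tl\phi)-\Hc(\phi)+2\re\big(\ip{\Hc'(\tl\phi)}{\tl u}-\ip{\Hc'(\phi)}u\big)-\sK-\tfrac14\sJ+C(\sD+\er).
\]
This is the first inequality in \eqref{eq:surgery}.
\end{proof}

\section{The Hamiltonian flow}\label{sec:flow}

In this section we prove Theorem \ref{thm:stab}. We may assume that $\Psi(0)$ has finitely many particle-number components, each of class $H^2$. Such vectors are dense in the form domain of $H$, and the flow preserves them. For fixed $\ep$ and $L$, the flow and both sides of the desired estimate are continuous in the form norm. This reduction justifies the differentiations below.

\subsection{Propagation of the a priori bounds}
Energy balance reads
\begin{equation}\label{eq:balance}
\frac d{dt}\Big(\sE(\Psi(t))+\int W\ev{\psi_x^*\psi_x}\Big)=\int\p_tW\ev{\psi_x^*\psi_x}.
\end{equation}
Let $\sE_*\coloneqq\sup_{|t|\le T}\sE(\Psi(t))$. By \eqref{eq:apriori} and \eqref{eq:mass}, we have $\sE_*\lesssim|\chi|+(|\chi|\sE_*)^{1/2}$, and so $\sE_*\lesssim|\chi|$. Thus \eqref{eq:bounds} and \eqref{eq:coercive} hold on $[-T,T]$, after enlarging the constants. We abbreviate
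\[
\mathsf Z\coloneqq\sD+\sK+\sJ+\er+\delta|\chi| .
\]

\subsection{The linearized equation}
Put $h_W\coloneqq-\Delta-\mu+W$. The linearization of \eqref{eq:GP} at $\phi$ is the real-linear operator
\[
\Lc u\coloneqq h_Wu+2\mu|\phi|^2u+\mu\phi^2\bar u ,
\]
which is symmetric with respect to $\re\ip\cdot\cdot$. The next lemma says that $u$ solves $i\p_tu=\Lc u$ up to a quadratic error and the time derivative of a small term.

\begin{lemma}\label{lem:lin}
Suppose that $|\p_t\zeta|+\sum_{|\alpha|\le2}|\p_x^\alpha\zeta|\lesssim\chi$. Define
\[
P_\zeta\coloneqq\iint\bar\ell\,\ev{b_xb_y},\qquad \ell(x,y)\coloneqq\kappa(x-y)\zeta(x)\phi(y).
\]
Then $P_\zeta=O(\er)$, and
\begin{equation}\label{eq:lin}
\frac d{dt}\big(\ip\zeta u-P_\zeta\big)=\ip{\p_t\zeta}u-i\ip\zeta{\Lc u}+O(\mathsf Z).
\end{equation}
\end{lemma}

\begin{proof}
The bound on $P_\zeta$ is \eqref{eq:p1}. In the Heisenberg picture,
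\[
i\p_tb_x=h_Wb_x+G_x,\qquad G_x\coloneqq F_x-\mu|\phi_x|^2\phi_x-\sigma(x),\qquad F_x\coloneqq\int v(x-y)\psi_y^*\psi_y\psi_x\,dy .
\]
In $F_x$, substitute $\psi_y^*=\ol{\phi_y}+b_y^*$ and $\psi_y\psi_x=f_\ep\phi_x\phi_y+Y_{xy}$. We have $\iint v|\zeta_x||\ev{b_y^*Y_{xy}}|\lesssim(\sD\sJ)^{1/2}$. Since $\int vf_\ep=\mu$, it follows that
\begin{equation}\label{eq:lin1}
\ip\zeta{i\p_tu}=\ip\zeta{h_Wu+\mu\phi^2\bar u}+\iint v\,\ol{\zeta_x\phi_y}\,\ev{Y_{xy}}+O(\mathsf Z).
\end{equation}
The term linear in $Y$ is too large, and $P_\zeta$ is designed to cancel it.

Since $[\psi_x,F_y]=\ep v(x-y)\psi_x\psi_y$, we have
\[
i\p_t\ev{b_xb_y}=(h_{W,x}+h_{W,y})\ev{b_xb_y}+\ep v\,\ev{\psi_x\psi_y}+\ev{G_xb_y+G_yb_x}.
\]
We integrate this against $\bar\ell$. By \eqref{eq:create} and \eqref{eq:bounds},
\[
\Big|\iint\bar\ell\,\ev{F_xb_y}\Big|\le\iint v(x-z)\|b^*(\ell_x)\psi_z\Psi\|\,\|\psi_z\psi_x\Psi\|\,dx\,dz\lesssim r^{1/2}|\chi|=\er .
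\]
The scalar part of $G_x$ contributes $O(r^2|\chi|)$, and $G_yb_x$ is treated in the same way. The terms with $h_W$ and with $\p_t\ell$ are covered by Lemma \ref{lem:pair}; for $\Delta_y$, we first exchange $x$ and $y$. Using $\ep\kappa=\omega_\ep$ on $\supp v$, we arrive at
\[
i\frac d{dt}P_\zeta=\iint v\,\ol{\zeta_x\phi_y}\,\big(f_\ep\ev{b_xb_y}+\omega_\ep\ev{\psi_x\psi_y}\big)+O(\mathsf Z).
\]
By \eqref{eq:Y} and $f_\ep+\omega_\ep=1$,
\[
f_\ep\ev{b_xb_y}+\omega_\ep\ev{\psi_x\psi_y}=\ev{Y_{xy}}-f_\ep\big(\phi_xu(y)+\phi_yu(x)\big).
\]
Hence
\[
i\frac d{dt}P_\zeta=\iint v\,\ol{\zeta_x\phi_y}\,\ev{Y_{xy}}-2\mu\ip\zeta{|\phi|^2u}+O(\mathsf Z).
\]
Subtracting this from \eqref{eq:lin1} proves \eqref{eq:lin}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}
We begin with the depletion, which we write as
\[
\sD=\int\chi\big(\ev{\psi_x^*\psi_x}-|\phi|^2\big)-2\re\ip{\chi\phi}u .
\]
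The continuity equations for $\psi$ and $\phi$ give
\[
\frac d{dt}\int\chi\big(\ev{\psi_x^*\psi_x}-|\phi|^2\big)=2\int\nabla\chi\cdot\im\big(\bar\phi\nabla u+\bar u\nabla\phi+\ev{b_x^*\nabla b_x}\big)+O(\delta|\chi|).
\]
On the other hand, \eqref{eq:approx} and an integration by parts show that
\[
2\re\big(\ip{\chi\p_t\phi}u-i\ip{\chi\phi}{\Lc u}\big)=2\int\nabla\chi\cdot\im\big(\bar\phi\nabla u+\bar u\nabla\phi\big)+O(\delta|\chi|).
\]
Lemma \ref{lem:lin} with $\zeta=\chi\phi$ therefore yields
\[
\frac d{dt}\big(\sD+2\re P_{\chi\phi}\big)=2\int\nabla\chi\cdot\im\ev{b_x^*\nabla b_x}+O(\mathsf Z).
\]
Now substitute $\nabla b_x=\nabla d_x-b^*(\nabla k_x)$. The first part contributes $O((\sD\sK)^{1/2})$. The second is the complex conjugate of an expression of the form \eqref{eq:p1}. Thus
\begin{equation}\label{eq:dD}
\frac d{dt}\big(\sD+2\re P_{\chi\phi}\big)=O(\mathsf Z).
\end{equation}

Next we consider the relative Hamiltonian. Let $\zeta\coloneqq\Hc'(\phi)+W\phi$, which satisfies the hypothesis of Lemma \ref{lem:lin}, and put
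\[
\sR_W\coloneqq\sR+\int W\ev{b_x^*b_x}=\Big(\sE+\int W\ev{\psi_x^*\psi_x}\Big)-\Big(\Hc(\phi)+\int W|\phi|^2\Big)-2\re\ip\zeta u .
\]
Then $\sR_W=\sR+O(\sD)$. Since $\p_t\phi=-i(\zeta+\sigma)$, we have
\[
\frac d{dt}\Big(\Hc(\phi)+\int W|\phi|^2\Big)=\int\p_tW|\phi|^2+O(\delta|\chi|),\qquad \p_t\zeta=\Lc(-i\zeta-i\sigma)+(\p_tW)\phi .
\]
By the symmetry of $\Lc$,
\[
\re\big(\ip{\p_t\zeta}u-i\ip\zeta{\Lc u}\big)=\re\ip{(\p_tW)\phi}u+O(\delta|\chi|).
\]
Combining these identities with \eqref{eq:balance} and Lemma \ref{lem:lin}, we obtain
\begin{equation}\label{eq:dR}
\frac d{dt}\big(\sR_W+2\re P_\zeta\big)=\int\p_tW\ev{b_x^*b_x}+O(\mathsf Z)=O(\mathsf Z).
\end{equation}

Finally, \eqref{eq:coercive} gives $\mathsf Z\lesssim\sD+|\sR|+\er+\delta|\chi|$. We integrate \eqref{eq:dD} and \eqref{eq:dR}, recall that $P_{\chi\phi}$ and $P_\zeta$ are $O(\er)$, and apply Gr\"onwall's inequality. This proves Theorem \ref{thm:stab}.\qed

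\section{The ground state and the thermodynamic limit}\label{sec:gs}

We now work along the sequence $(\ep_j,L_j)$ and suppress the index $j$. All limits are taken as $j\to\infty$, and implicit constants may depend on fixed cubes. We use the weight
\begin{equation}\label{eq:weight}
\chi(x)\coloneqq\frac12\Big(1+\frac{L^2}{\pi^2}\sum_{i=1}^3\sin^2\frac{\pi x_i}L\Big)^{-2}.
\end{equation}
On $[-L/2,L/2]^3$ it is comparable to $(1+|x|)^{-4}$. It is a weight with a constant independent of $L$, and $|\chi|\sim1$.

\subsection{Local condensation}
We quote three static results, in unscaled units. They are Theorem 2.2, Theorem 2.4 and Lemma 5.2 of \cite{LSSY}.

\begin{thm}[\cite{Dyson,LY,LS}]\label{thm:static}
Consider $h_N=-\sum_i\Delta_i+\sum_{i<j}V(x_i-x_j)$ for bosons in a cube of side $\ell$. Let $\varrho'=N/\ell^3$ and $\sy=4\pi\varrho'a^3/3$. There is a constant $C$ such that the following statements hold for all small $\sy$.
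\begin{enumerate}[(a)]
\item With periodic boundary conditions, $\inf\operatorname{spec}h_N\le4\pi a\varrho'N(1+C\sy^{1/3})$.
\item With Neumann boundary conditions and $\ell/a>C\sy^{-6/17}$, we have $h_N\ge4\pi a\varrho'N(1-C\sy^{1/17})$.
\item With periodic boundary conditions and $N\ge C\sy^{-1/17}$, every normalized symmetric $\Phi$ satisfies
\[
\frac1N\ip\Phi{h_N\Phi}\ge(1-C\sy^{1/17})\Big(4\pi a\varrho'+\int dX\int_{\Omega_X}|\nabla_1\Phi(x_1,X)|^2dx_1\Big).
\]
Here $X=(x_2,\dots,x_N)$, and $\Omega_X$ is the set of points at distance at least $a\sy^{-5/17}$ from all of $x_2,\dots,x_N$.
\end{enumerate}
\end{thm}

In our application $\sy\sim\ep^2$. Let $\Nn_Q^+$ denote the number of particles in $Q$ outside the constant mode of $Q$.

\begin{lemma}\label{lem:local}
The particle number $N$ of the ground state satisfies $\ep N/L^3\to1$. For every fixed cube $Q$,
\[
\|(\ep\Nn_Q-|Q|)\Psi_0\|\to0,\qquad \ep\ev{\Nn_Q^+}_{\Psi_0}\to0 .
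\]
\end{lemma}

\begin{proof}
Part (a), with $\lfloor L^3/\ep\rfloor$ particles, gives $e_0/L^3\le-\mu/2+o(1)$. Let $E_n$ be the Neumann ground state energy of $n$ particles in $Q$, as in Lemma \ref{lem:super}. We use translation invariance, and drop the interaction between $Q$ and its complement. This gives
\[
\ev{\ep E_{\Nn_Q}-\mu\ep\Nn_Q}\le|Q|\,e_0/L^3 .
\]
With $\nu=\ep n/|Q|$, we claim that
\[
\ep E_n/|Q|-\mu\nu+\mu/2\ge c_1(\nu-1)^2-o(1)
\]
uniformly in $n$, for some $c_1>0$. Indeed, this follows from $E_n\ge0$ for small $\nu$, from Lemma \ref{lem:super} for large $\nu$, and from (b) for the remaining compact range of $\nu$. We conclude that $\|(\ep\Nn_Q-|Q|)\Psi_0\|\to0$, and therefore $\ep N/L^3\to1$.

Now compare (a) with (c), and use translation invariance again. In our units,
\[
\ep N\int dX\int_{Q\cap\Omega_X}|\nabla_1\Psi_0|^2\to0,\qquad \ep N\int dX\int_Q|\nabla_1\Psi_0|^2\lesssim1,
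\]
and the balls excluded from $\Omega_X$ have radius of order $\ep^{7/17}$. For a function $g$ on $Q$ with mean $g_Q$, the Poincar\'e--Sobolev and H\"older inequalities give, as in \cite{LS},
\[
\|g-g_Q\|^2_{L^2(Q)}\lesssim\|\nabla g\|_{L^{6/5}(Q)}^2\lesssim\|\nabla g\|^2_{L^2(Q\cap\Omega_X)}+|Q\setminus\Omega_X|^{2/3}\|\nabla g\|^2_{L^2(Q)} .
\]
With $g=\Psi_0(\cdot,X)$, the left-hand side integrates against $\ep N\,dX$ to $\ep\ev{\Nn_Q^+}$.

Let $Q'$ be a larger concentric cube, and fix $R\ge1$. If at most $R/\ep$ points of $X$ lie in $Q'$, then $|Q\setminus\Omega_X|\lesssim R\ep^{4/17}\to0$. These configurations contribute $o(1)$. The others contribute at most $\ev{\ep\Nn_{Q'}1(\ep\Nn_{Q'}>R)}\lesssim1/R$. Let $R\to\infty$.
\end{proof}

Fix a real $g\in C_c^\infty(\R^3)$ with $\int g=1$. Let $z\coloneqq\psi(g)$ and $\hbar\coloneqq\ep\|g\|_2^2$, so that $[z,z^*]=\hbar$.

\begin{lemma}\label{lem:z}
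We have $\int\chi\|(\psi_x-z)\Psi_0\|^2\to0$ and $\|(z^*z-1)\Psi_0\|\to0$.
\end{lemma}

\begin{proof}
For a cube $Q\supset\supp g$, let $z_Q\coloneqq|Q|^{-1}\int_Q\psi_x$ and $z'\coloneqq z-z_Q$. Then
\[
\int_Q\|(\psi_x-z_Q)\Psi_0\|^2=\ep\ev{\Nn_Q^+},\qquad \|z'\Psi_0\|^2\lesssim\ep\ev{\Nn_Q^+}.
\]
Also $\|(\psi_x-z)\Psi_0\|\lesssim1$ uniformly in $x$, by translation invariance. Since $Q$ is arbitrary and $\chi$ has uniformly small tails, the first claim follows from Lemma \ref{lem:local}.

The operators $\Nn_Q^+\le\Nn_Q$ commute, so Lemma \ref{lem:local} also gives $\ev{\ep\Nn_Q\,\ep\Nn_Q^+}\to0$. Hence $z_Q^*z_Q=\ep(\Nn_Q-\Nn_Q^+)/|Q|$ satisfies $\|(z_Q^*z_Q-1)\Psi_0\|\to0$. Finally $z^*z-z_Q^*z_Q=z^*z'+z'^*z_Q$, and
\[
\|(z^*z'+z'^*z_Q)\Psi_0\|^2\lesssim\ev{\ep\Nn_Q(\ep\Nn_Q^++\ep)}\to0 .\qedhere
\]
\end{proof}

\subsection{Fixing the phase}

\begin{lemma}\label{lem:phase}
For each integer $M\ge2$, there is a sequence of vectors $\Phi\in\F$ whose $N$-particle component is exactly $\Psi_0$, and such that
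\[
\|\Phi\|^2\to\frac{2M^2+1}{3M},\qquad \ip\Phi{(H-e_0)\Phi}\to0,\qquad \limsup\int\chi\|(\psi_x-1)\Phi\|^2\le\frac CM .
\]
The constant $C$ is independent of $M$.
\end{lemma}

\begin{proof}
Let $\Theta\coloneqq e^{1-z^*z}$. For $m\ge1$, define
\[
\Psi^{(m)}\coloneqq z^m\Theta\Psi_0,\qquad \Psi^{(-m)}\coloneqq(z^*)^m\Theta\Psi_0,\qquad \Psi^{(0)}\coloneqq\Psi_0 .
\]
The vector $\Psi^{(m)}$ has $N-m$ particles. By $[z,z^*]=\hbar$ and Lemma \ref{lem:z}, for each fixed $m\in\Z$,
\[
\|\Psi^{(m)}\|\to1,\qquad \|z\Psi^{(m)}-\Psi^{(m+1)}\|\to0 .
\]
Set $\Phi\coloneqq\sum_m\lambda_m\Psi^{(m)}$, with $\lambda_m\coloneqq(1-|m|/M)_+$. By orthogonality, $\|\Phi\|^2\to\sum\lambda_m^2=(2M^2+1)/(3M)$, and
\begin{equation}\label{eq:cap}
\|(z-1)\Phi\|^2\to\sum_m(\lambda_{m-1}-\lambda_m)^2=\frac2M .
\end{equation}

We next represent $\Phi$ by the Weyl operators $D(\xi)\coloneqq e^{i(\bar\xi z+\xi z^*)}$, $\xi\in\C$. They satisfy $D(\xi)^*\psi_xD(\xi)=\psi_x+i\ep\xi g(x)$. Mehler's formula reads
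\[
e^{-z^*z}=\frac{\hbar}{\pi(1-e^{-\hbar})}\int_\C e^{-\frac\hbar2\coth(\frac\hbar2)|\xi|^2}D(\xi)\,d\xi .
\]
Moreover $zD=(-i\p_{\bar\xi}+\frac i2\hbar\xi)D$ and $z^*D=(-i\p_\xi-\frac i2\hbar\bar\xi)D$. After integrating by parts, we get
\[
\Phi=\Psi_0+\int_\C p(\xi)D(\xi)\Psi_0\,d\xi ,
\]
where, for fixed $M$, the functions $p$ are bounded in $\Sc(\C)$ uniformly in $j$.

It follows that $\|(\psi_x-z)\Phi\|\le C_M(\|(\psi_x-z)\Psi_0\|+\ep)$. Together with Lemma \ref{lem:z} and \eqref{eq:cap}, this proves the last assertion.

For the energy, let $\zeta=i\ep\xi g$. Since $\Psi_0$ has a definite particle number, all cross terms vanish when $\psi$ is replaced by $\psi+\zeta$ in \eqref{eq:H}. Therefore
\[
\sE(D(\xi)\Psi_0)=\|\nabla\zeta\|^2-\mu\|\zeta\|^2+\frac12\iint v\Big(\|(\zeta_x\psi_y+\zeta_y\psi_x)\Psi_0\|^2+|\zeta_x\zeta_y|^2\Big)\lesssim\ep^2(1+|\xi|)^4 .
\]
By the triangle inequality, $\|(H-e_0)^{1/2}\Phi\|\le C_M\ep$.
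\end{proof}

\subsection{Proof of Theorem \ref{thm:ham}}
For $\phi\in1+\Sc(\R^3)$, let $\phi_L\coloneqq1+\eta(4x/L)(\phi-1)$, regarded as a function on $\Lambda$. Then $\phi_L-1$ is dominated by the weight \eqref{eq:weight}, with a constant independent of $L$, and $\Hc(\phi_L)\to\Hc(\phi)$. If $\phi$ solves \eqref{eq:GP}, the same holds uniformly on $[-T,T]$, and $\phi_L$ satisfies \eqref{eq:approx} with $\delta\to0$. This follows from Proposition \ref{prop:GWP}.

Consider states with $\sE(\Psi)$ bounded. Lemma \ref{lem:apriori} and \eqref{eq:mass}, applied to all translates of $\chi$, show that $\sup_x\ev{\ep\Nn_{Q_x}}$ is bounded. Hence such states condense to $\phi$ if and only if $\sD(\Psi|\phi_L)\to0$. Note also that
\begin{equation}\label{eq:RE}
\sR(\Psi|\phi_L)=\sE(\Psi)-\Hc(\phi_L)+O\big(\sD(\Psi|\phi_L)^{1/2}\big).
\end{equation}

For (i), we may assume that $\sE$ is bounded. The claim then follows from \eqref{eq:coercive} and \eqref{eq:RE}.

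For (ii), normalize the vectors of Lemma \ref{lem:phase}, and let $M\to\infty$ slowly with $j$. This gives states $\Psi$ with $\sD(\Psi|1)\to0$ and $\sE(\Psi)\to0$. Apply Proposition \ref{prop:surgery} to them, with $\phi\equiv1$ and $\tl\phi=(\phi_0)_L$. By \eqref{eq:RE}, the states $\tl\Psi$ condense to $\phi_0$ and satisfy $\limsup\sE(\tl\Psi)\le\Hc(\phi_0)$. The reverse inequality is (i).

Part (iii) follows from Theorem \ref{thm:stab} and \eqref{eq:RE}.\qed

\subsection{Proof of Theorem \ref{thm:main}}
Fix $M$, and let $\Phi(t)$ solve \eqref{eq:Sch} with the datum from Lemma \ref{lem:phase}. We apply Theorem \ref{thm:stab} to $\Phi/\|\Phi\|$ and $\phi_L$. Since $\phi_L(0)\equiv1$, we have $\sR(0)=\sE(\Phi/\|\Phi\|)\to0$, and the constant $C_0$ can be chosen independently of $M$. Multiplying the estimate by $\|\Phi\|^2$, we obtain
\begin{equation}\label{eq:PhiT}
\limsup\ \sup_{|t|\le T}\int_Q\|(\psi_x-\phi(t,x))\Phi(t)\|^2dx\le\frac CM .
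\end{equation}

Let $\pi_t$ be the orthogonal projection in $L^2(Q)$ onto the span of $\phi(t)|_Q$, and let $\alpha_t\coloneqq\|\phi(t)\|_{L^2(Q)}$. Consider the nonnegative observables
\[
X_1\coloneqq\ep\,d\Gamma(1_Q-\pi_t),\qquad X_2\coloneqq\big(\sqrt{\ep\Nn_Q}-\alpha_t\big)^2 .
\]
Both commute with the particle number. With $b_x=\psi_x-\phi(t,x)$, we have
\[
X_1\le\int_Qb_x^*b_x,\qquad X_2\le\int_Qb_x^*b_x+2\alpha_t\sqrt\ep .
\]
The first inequality holds because $(1_Q-\pi_t)\phi(t)=0$. The second follows from $\re\psi(1_Q\phi(t))\le\alpha_t\sqrt{\ep\Nn_Q+\ep}$.

The flow conserves the particle number, so $\Psi_j(t)$ is exactly the $N$-particle component of $\Phi(t)$. Therefore
\[
\ev{X_1+X_2}_{\Psi_j(t)}\le\ip{\Phi(t)}{(X_1+X_2)\Phi(t)} .
\]
The left-hand side does not depend on $M$. By \eqref{eq:PhiT}, it tends to zero uniformly for $|t|\le T$.

The convergence $\ev{X_2}\to0$ gives the first statement in \eqref{eq:main2}. In particular, $\gamma_Q\coloneqq1_Q\gamma_j(t)1_Q$ satisfies $\Tr\gamma_Q-\alpha_t^2\to0$. Since $\Tr((1_Q-\pi_t)\gamma_Q)=\ev{X_1}$, we have
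\[
\Tr|\gamma_Q-\pi_t\gamma_Q\pi_t|\le\ev{X_1}+2\big(\ev{X_1}\Tr\gamma_Q\big)^{1/2}\to0 .
\]
This proves \eqref{eq:main1}.

By \eqref{eq:main1}, the density $\ev{\psi_x^*\psi_x}$ converges to $|\phi|^2$ in $L^1_{\mathrm{loc}}$, uniformly for $|t|\le T$. We integrate \eqref{eq:balance} in time, and compare it with the same identity for $\Hc(\phi)+\int W|\phi|^2$. Since $\sE(\Psi_0)=0=\Hc(1)$, we obtain $\sE(\Psi_j(t))\to\Hc(\phi(t))$.\qed

\appendix

\section{A crude lower bound on the local energy}

\begin{lemma}\label{lem:super}
Let $Q$ be a fixed cube. Let $E_n$ be the ground state energy of
\[
-\sum_i\Delta_i+\sum_{i<j}\ep^{-2}V((x_i-x_j)/\ep)
\]
on $Q^n$, with Neumann boundary conditions. Then $E_n\gtrsim\ep n^2$ for all $n\ge2$ and $\ep\le1$, with a constant depending only on $V$ and the side of $Q$.
\end{lemma}

\begin{proof}
Let $V\ge V_0>0$ on the ball of radius $R_0$. We divide $Q$ into $m^3$ congruent cubes. Choose $m_0\sim\ep^{-1}$ so that, for $m=m_0$, these cubes have diameter at most $R_0\ep$.

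If $n\ge2m_0^3$, take $m=m_0$. At least $n^2/(4m_0^3)$ pairs of particles then share a cube. The potential energy alone is $\gtrsim\ep^{-2}\ep^3n^2$.

Otherwise, take $m=\lfloor(n/2)^{1/3}\rfloor\le m_0$. Let $Q'$ be one of the small cubes and let $y\in Q'$. For $g\in H^1(Q')$ with mean $g_{Q'}$, put
\[
\mathcal E\coloneqq\int_{Q'}\Big(|\nabla g|^2+\tfrac12\ep^{-2}V((x-y)/\ep)|g|^2\Big)dx .
\]
The set $S=Q'\cap\{|x-y|\le R_0\ep\}$ has volume comparable to $\ep^3$. By the H\"older and Poincar\'e--Sobolev inequalities,
\[
\ep^3|g_{Q'}|^2\lesssim\int_S|g|^2+\ep^2\|g-g_{Q'}\|^2_{L^6(Q')}\lesssim\ep^2\mathcal E .
\]
Hence $\|g\|_{L^2(Q')}^2\lesssim(m^{-3}\ep^{-1}+m^{-2})\mathcal E\lesssim m^{-3}\ep^{-1}\mathcal E$.

Apply this to each particle, with the other particles held fixed, in each cube that contains one of them. At most $m^3\le n/2$ particles are alone in their cubes. Therefore $E_n\gtrsim\ep m^3n\gtrsim\ep n^2$.
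\end{proof}

\section{The Cauchy problem for the GP equation}\label{app:GP}

For $W=0$, global well-posedness in $1+H^1$ is due to B\'ethuel and Saut \cite{BeSa}; see also \cite{Gerard}. We recall the standard argument in the form that we need.

\begin{prop}\label{prop:GWP}
For $W$ as in Section \ref{sec:main} and $\phi_0\in1+\Sc(\R^3)$, equation \eqref{eq:GP} has a unique global solution with $\phi-1\in C^\infty(\R;\Sc(\R^3))$.
\end{prop}

\begin{proof}
The function $w=\phi-1$ solves
\[
i\p_tw+\Delta w=\big(\mu(2\re w+|w|^2)+W\big)(1+w).
\]
This equation is $H^1$-subcritical. Strichartz estimates give a unique local solution in $C_tH^1\cap L^2_tW^{1,6}$, with a lifespan controlled by $\|w\|_{H^1}$. Since $W$ has compact support in space,
\begin{align*}
\frac d{dt}\Big(\Hc(\phi)+\int W|\phi|^2\Big)&=\int\p_tW|\phi|^2\lesssim1+\Hc(\phi)^{1/2},\\
\frac d{dt}\|w\|_2^2&=2\im\int\bar w\big(\mu(|\phi|^2-1)+W\big)\lesssim\|w\|_2\big(1+\Hc(\phi)^{1/2}\big).
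\end{align*}
Also $|\int W|\phi|^2|\lesssim1+\Hc(\phi)^{1/2}$. Thus the solution is global.

As $W^{1,6}\subset L^\infty$, the function $\|w(t)\|_\infty^2$ is locally integrable in time. Moser's inequality then propagates every $H^k$ norm. Finally, $w$ solves a linear equation whose coefficients are smooth and bounded with all their derivatives. Commuting this equation with $x^\alpha$ and inducting on $|\alpha|$ propagates all weighted Sobolev norms.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BdOS} N.~Benedikter, G.~de Oliveira, and B.~Schlein, \emph{Quantitative derivation of the Gross--Pitaevskii equation}, Comm. Pure Appl. Math. 68 (2015), 1399--1482.

\bibitem{BeSa} F.~B\'ethuel and J.-C.~Saut, \emph{Travelling waves for the Gross--Pitaevskii equation I}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 70 (1999), 147--238.

\bibitem{BKR} O.~Bratteli, A.~Kishimoto, and D.~W. Robinson, \emph{Ground states of quantum spin systems}, Comm. Math. Phys. 64 (1978), 41--48.

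\bibitem{BR} O.~Bratteli and D.~W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, 2nd ed., Springer, 1997.

\bibitem{BBCO} C.~Brennecke, M.~Brooks, C.~Caraci, and J.~Oldenburg, \emph{A short proof of Bose--Einstein condensation in the Gross--Pitaevskii regime and beyond}, Ann. Henri Poincar\'e 26 (2025).

\bibitem{BS} C.~Brennecke and B.~Schlein, \emph{Gross--Pitaevskii dynamics for Bose--Einstein condensates}, Anal. PDE 12 (2019), 1513--1596.

\bibitem{BFS} B.~Brietzke, S.~Fournais, and J.~P. Solovej, \emph{A simple 2nd order lower bound to the energy of dilute Bose gases}, Comm. Math. Phys. 376 (2020), 323--351.

\bibitem{COS} C.~Caraci, J.~Oldenburg, and B.~Schlein, \emph{Quantum fluctuations of many-body dynamics around the Gross--Pitaevskii equation}, arXiv preprint, 2023.

\bibitem{CHPS} T.~Chen, C.~Hainzl, N.~Pavlovi\'c, and R.~Seiringer, \emph{Unconditional uniqueness for the cubic Gross--Pitaevskii hierarchy via quantum de Finetti}, Comm. Pure Appl. Math. 68 (2015), 1845--1884.

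\bibitem{Daf} C.~M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979), 167--179.

\bibitem{DFPP} D.-A. Deckert, J.~Fr\"ohlich, P.~Pickl, and A.~Pizzo, \emph{Dynamics of sound waves in an interacting Bose gas}, Adv. Math. 293 (2016), 275--323.

\bibitem{Dyson} F.~J. Dyson, \emph{Ground-state energy of a hard-sphere gas}, Phys. Rev. 106 (1957), 20--26.

\bibitem{ESY07} L.~Erd\"os, B.~Schlein, and H.-T. Yau, \emph{Derivation of the cubic non-linear Schr\"odinger equation from quantum dynamics of many-body systems}, Invent. Math. 167 (2007), 515--614.

\bibitem{ESY10} L.~Erd\"os, B.~Schlein, and H.-T. Yau, \emph{Derivation of the Gross--Pitaevskii equation for the dynamics of Bose--Einstein condensate}, Ann. of Math. 172 (2010), 291--370.

\bibitem{Fournais} S.~Fournais, \emph{Length scales for BEC in the dilute Bose gas}, in Partial Differential Equations, Spectral Theory, and Mathematical Physics, EMS Press, 2021, 115--133.

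\bibitem{FS} S.~Fournais and J.~P. Solovej, \emph{The energy of dilute Bose gases}, Ann. of Math. 192 (2020), 893--976.

\bibitem{Gerard} P.~G\'erard, \emph{The Cauchy problem for the Gross--Pitaevskii equation}, Ann. Inst. H. Poincar\'e C 23 (2006), 765--779.

\bibitem{Gross} E.~P. Gross, \emph{Structure of a quantized vortex in boson systems}, Nuovo Cimento 20 (1961), 454--477.

\bibitem{KM} S.~Klainerman and M.~Machedon, \emph{On the uniqueness of solutions to the Gross--Pitaevskii hierarchy}, Comm. Math. Phys. 279 (2008), 169--185.

\bibitem{Lewin} M.~Lewin, \emph{Geometric methods for nonlinear many-body quantum systems}, J. Funct. Anal. 260 (2011), 3535--3595.

\bibitem{LS} E.~H. Lieb and R.~Seiringer, \emph{Proof of Bose--Einstein condensation for dilute trapped gases}, Phys. Rev. Lett. 88 (2002), 170409.

\bibitem{LSSY} E.~H. Lieb, R.~Seiringer, J.~P. Solovej, and J.~Yngvason, \emph{The Mathematics of the Bose Gas and its Condensation}, Birkh\"auser, 2005.

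\bibitem{LY} E.~H. Lieb and J.~Yngvason, \emph{Ground state energy of the low density Bose gas}, Phys. Rev. Lett. 80 (1998), 2504--2507.

\bibitem{iter} \emph{Locally uniform-in-time control for the effective dynamics of weakly interacting bosons in the iterated high-density thermodynamic limit}, arXiv:2612.11427, 2026.

\bibitem{MNPRS} D.~Mendelson, A.~R. Nahmod, N.~Pavlovi\'c, M.~Rosenzweig, and G.~Staffilani, \emph{A rigorous derivation of the Hamiltonian structure for the nonlinear Schr\"odinger equation}, Adv. Math. 365 (2020), 107054.

\bibitem{OAI} OpenAI, \emph{Ground-state condensation in the dilute hard-sphere gas}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{PPS} S.~Petrat, P.~Pickl, and A.~Soffer, \emph{Derivation of the Bogoliubov time evolution for a large volume mean-field limit}, Ann. Henri Poincar\'e 21 (2020), 461--498.

\bibitem{Pickl} P.~Pickl, \emph{Derivation of the time dependent Gross--Pitaevskii equation with external fields}, Rev. Math. Phys. 27 (2015), 1550003.

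\bibitem{Pit} L.~P. Pitaevskii, \emph{Vortex lines in an imperfect Bose gas}, Sov. Phys. JETP 13 (1961), 451--454.

\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991), 63--80.

\end{thebibliography}

\end{document}
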